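\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\bK}{\mathbf K}
\newcommand{\bk}{\mathbf k}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sL}{\mathcal L}
\newcommand{\sX}{\mathcal X}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hdeg}{\widehat{deg}}

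\begin{document}

\title{Abundance for $n$-folds in positive characteristic when $\nu=n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)$ be a projective log canonical pair of dimension $n$ over an arbitrary field of characteristic $p>0$. We show that if $K_X+B$ is nef of numerical dimension $n-1$, then its Kodaira dimension is $n-1$. For $n=3$ we deduce that $K_X+B$ is semi-ample. There is no restriction on $n$ or $p$, and we assume neither resolution of singularities nor the Minimal Model Program.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Minimal Model Program (MMP) aims to reduce birational classification to the study of Mori fibre spaces and minimal models. The geometry of a minimal model should in turn be governed by its pluricanonical systems, in the following sense.

\medskip
\noindent\textbf{Abundance conjecture.}
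If $(X,B)$ is a projective log canonical (lc) pair with $K_X+B$ nef, then $\kappa(K_X+B)=\nu(K_X+B)$, and moreover $K_X+B$ is semi-ample.
\medskip

In characteristic $0$, the threefold case is in \cite{Kaw,KMM}, and a proof in all dimensions appeared recently in \cite{OA1}. For threefolds over a perfect field of characteristic $p>3$, non-vanishing and the case of nef dimension at most $2$ are in \cite{XZ,Wit,Xu1}. Z.~Xu \cite{Xu2} proved the case $\nu=2$. The case $\nu=1$ is treated by Bernasconi, Witaszek and Xu \cite{BWX} for $p>42$ and in \cite{OA3} for $p>3$. All these results in characteristic $p$ depend on resolution of singularities and the MMP in dimension $3$. We extend the case $\nu=2$ to every dimension, every positive characteristic and every ground field.

\begin{theorem}[Theorem \ref{main}]\label{intro1}
Let $(X,B)$ be a projective lc pair of dimension $n$ over a field of characteristic $p>0$. Assume that $K_X+B$ is nef and $\nu(K_X+B)=n-1$. Then
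$$\kappa(K_X+B)=n-1.$$
If $n\le 3$, then $K_X+B$ is semi-ample.
\end{theorem}

The lc hypothesis cannot be dropped: take $\PP^2$ blown up at nine very general points, with $B$ twice the anticanonical curve. For $n\ge4$ we prove only the equality $\kappa=\nu$, and not semi-ampleness. Semi-ampleness in Theorem \ref{intro1} would imply abundance for every smooth minimal model $Y$ of dimension $n-2$, whatever its numerical dimension. To see this, equip $\PP_Y(\sO\oplus\sO(A))$, for $A$ very ample, with its negative section and two general tautological divisors, and multiply by an elliptic curve.

We say that a nef divisor has \emph{property} (T) if it is torsion on every possibly reducible curve on which it has degree zero. Theorem \ref{intro1} comes from the next two results, which we state here over an uncountable algebraically closed field of characteristic $p$.

\begin{theorem}[Theorem \ref{torsion}]\label{intro2}
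If $(X,B)$ is a projective lc pair and $K_X+B$ is nef, then $K_X+B$ has property \textup{(T)}.
\end{theorem}

\begin{theorem}[Theorem \ref{special}]\label{intro3}
Let $L$ be a nef Cartier divisor with property \textup{(T)} on a normal projective variety $X$ of dimension $n$. If $\nu(L)=n-1$ and $K_X\cdot L^{n-1}\le0$, then $\kappa(L)=n-1$.
\end{theorem}

\noindent\textbf{Sketch of the proof of Theorem \ref{intro1}.}

Theorem \ref{intro2} follows, by a height argument, from a semipositivity statement for a model of $X$ over $\Fp$. Semipositivity for $F$-pure fibres is due to Patakfalvi \cite{Pat}. To treat lc fibres we replace the trace of Frobenius by a Wronskian determinant. We measure differential forms at valuations as Temkin does in \cite{Tem}, and we avoid log resolutions by an approximation argument in the spirit of \cite{ELS}.

We prove Theorem \ref{intro3} by induction on $n$. If $X$ is covered by $L$-trivial curves, it follows from (T). Otherwise the cotangent sheaf is strongly semistable, and we reach a contradiction in two stages.

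First we construct a divisor that behaves like a union of fibres of the expected genus one fibration. Here we use an idea from the proof of non-vanishing in characteristic $0$ in \cite{OA1,OA2}: on a $\PP^1$-bundle over $X\times X$, a jet determinant vanishes too much along the diagonal unless there are subvarieties of small degree. Versions with ordinary jets appear in \cite{Jet1,Jet2}. In characteristic $p$ we need a substitute for the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL} (Lemma \ref{diff}), and an argument that excludes possibly inseparable correspondences.

Then we turn this divisor into sections by the Riemann--Roch argument of Kawamata \cite{Kaw} and Xu \cite{Xu2}, using Langer's Bogomolov inequality. In place of the MMP, we contract divisors on an open set whose complement is invisible to $L^{n-2}$ (Proposition \ref{key}). This gives $\kappa\ge n-2$, and the last step takes place on a surface.

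\medskip
\noindent\textbf{Notation and conventions.}

$\bullet$ A pair $(X,B)$ consists of a normal variety and an effective $\Q$-divisor with $K_X+B$ $\Q$-Cartier.

$\bullet$ Outside Section 3 and Subsection 5.3, the ground field is uncountable and algebraically closed of characteristic $p>0$. The data at hand are defined over a countable algebraically closed subfield $k_0$. A closed point is \emph{generic} if it lies in no proper closed subset defined over $k_0$.

$\bullet$ A Cartier divisor and its pullbacks are usually denoted by the same letter. On a normal variety, $\Omega$ and its symmetric powers and Frobenius pullbacks are taken to be reflexive.

$\bullet$ We use flattening \cite{RG} and alterations \cite{dJ} freely. The Hodge index theorem means the following: if $\Theta$ is a product of $\dim X-2$ nef divisors, the form $N\cdot N'\cdot\Theta$ has at most one positive eigenvalue.

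\section{Preliminaries}

This section collects the facts on nef divisors and slopes that we need.

\subsection{Nef divisors of numerical dimension $n-1$}

Let $L$ be a nef Cartier divisor with $\nu(L)=n-1$ on a normal projective variety $X$ of dimension $n$. We call a Weil divisor $D$ \emph{null} if $D\cdot L^{n-1}=0$.

\begin{lemma}\label{num}
\textup{(1)} A Cartier divisor $N$ satisfies $N\cdot L^{n-1}>0$ if and only if $N+tL$ is big for $t\gg0$.

\textup{(2)} Let $\beta$ be a product of $n-1$ nef divisors, or the generic fibre of an almost holomorphic map of relative dimension one. If $L\cdot\beta=0$, then there is $c\ge0$ with $D\cdot\beta=c\,D\cdot L^{n-1}$ for all Weil divisors $D$.

\textup{(3)} Let $n\ge2$, let $N_1,N_2$ be nef null Cartier divisors, and let $G\sim N_1-N_2$ be effective and nonzero. Put $M=L+N_1+N_2$. Then $\nu(M)=n-1$, $G\cdot M^{n-1}=G^2\cdot M^{n-2}=0$, and $\nu(M|_D)=n-2$ for some component $D$ of $G$.
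\end{lemma}

\begin{proof}
(1) A big divisor is a sum of an ample and an effective $\Q$-divisor, which gives one direction. For the other, write $N=A_1-A_2$ with $A_i$ ample and apply Siu's criterion \cite[2.2.15]{Laz}, noting that
$$(A_1+tL)^n-n(A_1+tL)^{n-1}\cdot A_2=nt^{n-1}N\cdot L^{n-1}+O(t^{n-2}).$$

(2) By (1), $N\cdot L^{n-1}>0$ implies $N\cdot\beta\ge0$. So the two linear forms are proportional on Cartier divisors. For a prime Weil divisor $D$, apply this on the normalized blow-up of $D$, where both forms vanish on the exceptional divisors.

(3) By (1), $M$ is not big. So all products of $n$ divisors among $L,N_1,N_2$ vanish, which gives everything but the last claim. Let $j\le n-2$ be the maximum of $\nu(M|_D)$ over the components of $G$, and suppose $j\le n-3$. For $A$ ample put $\langle N,N'\rangle=N\cdot N'\cdot M^j\cdot A^{n-2-j}$. Then $\langle M,M\rangle>0$ and $0\le\langle G,N_i\rangle\le\langle G,M\rangle=0$, so $\langle G,G\rangle=0$. The Hodge index theorem gives $\langle G,A\rangle=0$, contrary to the choice of $j$.
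\end{proof}

\begin{lemma}\label{coh}
Let $L$ be any nef Cartier divisor on a projective variety $X$, and let $\sF$ be a coherent sheaf with support $Z$ of dimension $d$. As $t\to\infty$, the following hold.

\textup{(1)} $h^i(\sF(tL))$ is $O(t^{d-i})$, and it is $O(t^e)$ if $\nu(L)\le e$ on every component of $Z$.

\textup{(2)} Let $N$ be Cartier. Assume that on each $d$-dimensional component of $Z$, either $N+tL$ is big for $t\gg0$ or $\nu(L)\le d-2$. Then $h^1(\sF(mN+tL))=O(t^{d-2})$ for each fixed $m\gg0$.

\textup{(3)} If $\dim X=n\ge2$ and $\nu(L)=n-1$, then $h^i(\sF(tL))=O(t^{n-3})$ for $i\ge2$.
\end{lemma}

\begin{proof}
Throughout, $A$ is ample enough for Fujita's vanishing theorem \cite{Fuj}. In (1) and (2) we may assume by d\'evissage that $Z$ is integral and $\sF$ is torsion-free on $Z$.

(1) The first bound is \cite[1.4.40]{Laz}. For the second, embed $\sF$ in $\sO_Z(A)^{\oplus r}$ with torsion cokernel, note that $\chi(Z,A+tL)=O(t^e)$, and use induction on $d$.

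(2) By (1) we may assume that $N+t_0L$ is big on $Z$. For $m\gg0$ there is a map $\sF(A)\to\sF(mN+mt_0L)$ which is injective with cokernel of smaller dimension. Twist by multiples of $L$ and apply (1).

(3) The divisor $L$ is big on a general member of $|A|$, and $h^i(\sF(tL))\le h^{i-1}(\sF(A+tL)|_A)$. Apply (1), and (2) with $N=0$.
\end{proof}

\subsection{Trivial curves}

\begin{definition}
A nef $\Q$-Cartier divisor $L$ on a projective variety has \emph{property} (T) if $L|_C$ is torsion for every reduced, possibly reducible, curve $C$ with $L\cdot C=0$.
\end{definition}

Along a finite universal homeomorphism, sections of a line bundle descend after raising them to a suitable power of $p$ \cite[Lemma 1.4]{Kee}. So we may allow non-reduced $C$ in the definition. Semi-ample divisors have (T). The property is preserved by sums and pullbacks. It is also preserved by norms along finite flat morphisms, because norms commute with base change.

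Recall that $L$ has an almost holomorphic nef reduction map \cite{Nef}, whose target has dimension at least $\nu(L)$. So if $\nu(L)=\dim X-1$ and $X$ is covered by $L$-trivial curves, this map has relative dimension one.

\begin{lemma}\label{covered}
Let $X$ be normal projective of dimension $n$, and let $L$ be nef with \textup{(T)} and $\nu(L)=n-1$. If $X$ is covered by $L$-trivial curves, then $\kappa(L)=n-1$. If moreover $n\le3$, then $L$ is semi-ample.
\end{lemma}

\begin{proof}
Both conclusions can be checked on a normal alteration of $X$. Flattening the nef reduction and altering its base, we may therefore assume that there is an equidimensional fibration $f:X\to T$ in $L$-trivial curves, with $T$ smooth projective. The fibre over a generic closed point is a base change of the generic fibre over $k_0$. So by (T), $L$ is $\Q$-linearly equivalent to a vertical divisor. As $L$ is nef, Zariski's lemma over the codimension one points of $T$ gives $L\sim_\Q f^*H$. Then $H$ is nef with $H^{n-1}>0$, so $\kappa(L)=n-1$.

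If $n\le2$, then $H$ is ample. If $n=3$, the normalization of a general hypersurface section of large degree is finite and flat over the smooth surface $T$. Taking norms, we see that $H$ has (T). By Keel's theorem \cite[Theorem 0.2]{Kee}, a nef divisor in characteristic $p$ is semi-ample if it is so on the union of the subvarieties where it is not big. For $H$ this union is a finite union of $H$-trivial curves. Hence $H$ is semi-ample.
\end{proof}

\subsection{Slope stability and $1$-foliations}

Slopes on a normal projective variety are taken with respect to a numerically nontrivial product of nef divisors. We use the following standard facts \cite{Lan1,Lan4,JLR}. The Harder--Narasimhan filtration of some Frobenius pullback of a torsion-free sheaf has strongly semistable quotients. Strong semistability is preserved by tensor products, symmetric and exterior powers, and generically finite pullback. We also use three theorems.

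\begin{theorem}[{\cite[Theorem 3.2]{Lan1}}]\label{bog}
Let $L$ be nef on a smooth projective $n$-fold, with $L^{n-1}\not\equiv0$. If $\sE$ is a strongly $L^{n-1}$-semistable torsion-free sheaf of rank $r$, then $2r\ch_2(\sE)\cdot L^{n-2}\le c_1(\sE)^2\cdot L^{n-2}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.3]{Lan2}}]
Let $H$ be very ample on a normal projective $m$-fold. If $\sE$ is torsion-free of rank $r$ and $\mu\ge\max\{0,\mu_{\max}(\sE)\}$, then
$$h^0(\sE)\le rH^m\binom{\mu/H^m+\ln(r+1)+m}{m}.$$
\end{theorem}

In particular, let $M$ be an ample $\Q$-divisor, and let $\sE_l$ be torsion-free sheaves whose ranks grow polynomially in $l$. If $\mu_{\max}(\sE_l)\le clM^m$ with respect to $M^{m-1}$, where $c>0$, then
\begin{equation}\label{LS}
h^0(\sE_l)\le(1+o(1))\operatorname{rk}(\sE_l)\,(cl)^mM^m/m!.
\end{equation}

\begin{theorem}[{Miyaoka--Mori, \cite[II.5.8]{Kol}}]\label{MM}
Let $C$ be a curve in the smooth locus of a projective $n$-fold $X$ with $K_X\cdot C<0$, and let $L$ be nef. Then through every point of $C$ there is a rational curve $\Gamma$ with $L\cdot\Gamma\le2n\,L\cdot C/(-K_X\cdot C)$.
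\end{theorem}

The next lemma uses the foliation method of \cite{Lan3}, but needs no bound on $p$.

\begin{lemma}\label{ss}
Let $L$ be a nef Cartier divisor with $\nu(L)=n-1$ on a normal projective $n$-fold $X$ which is not covered by $L$-trivial curves. Then $K_X\cdot L^{n-1}\ge0$. If equality holds, then $\Omega_X$ is strongly $L^{n-1}$-semistable.
\end{lemma}

\begin{proof}
Suppose $K_X\cdot L^{n-1}<0$. Apply Theorem \ref{MM} to general complete intersection curves of a multiple of $tL+A$, with $A$ ample and $t\gg0$. We get curves with $L\cdot\Gamma<1$ through general points, a contradiction.

Assume $K_X\cdot L^{n-1}=0$. Let $\sF\subseteq T_X$ be a $1$-foliation, that is, a saturated subsheaf closed under brackets and $p$-th powers. The quotient $X\to X/\sF$ is a finite universal homeomorphism along which $pL$ descends, and $K_{X/\sF}$ pulls back to $K_X-(p-1)c_1(\sF)$ \cite{Eke}. The first assertion for $X/\sF$ shows that $\sF$ has degree at most $0$.

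Let $e$ be minimal such that the Harder--Narasimhan filtration of $F^{e*}T_X$ has strongly semistable quotients. Suppose $e>0$. By Cartier descent, some step $\sG$ of the filtration is not preserved by the canonical connection $\nabla$. So the $\sO_X$-linear map
$$T_X\to\mathcal Hom(\sG,F^{e*}T_X/\sG),\qquad\xi\mapsto\nabla_\xi,$$
is nonzero. Its target has negative maximal slope, so its kernel has positive degree. The kernel is a $1$-foliation, since $\nabla$ has zero curvature and zero $p$-curvature. This is impossible, so $e=0$.

If $T_X$ is not semistable, its maximal destabilizing subsheaf $\sF$ is thus strongly semistable of positive slope. Then there are no nonzero maps from $\wedge^2\sF$ or $F^*\sF$ to $T_X/\sF$. So $\sF$ is a $1$-foliation, again a contradiction.
\end{proof}

\section{Log canonical divisors on trivial curves}

The goal of this section is Theorem \ref{intro2}. In the first two subsections, $k_1$ is a finitely generated field over $\Fp$, $(X,B)$ is a projective lc pair over $k_1$, and $L=r(K_X+B)$ is Cartier.

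\subsection{Wronskians and valuations}

Let $\bK=k_1(X)$, and let $N$ be its transcendence degree over $\Fp$. The regular locus of $X$ is essentially smooth over $\Fp$, and there we identify $\omega_X$ with $\wedge^N\Omega_{X/\Fp}$. For a $p$-basis $x=(x_1,\dots,x_N)$ of $\bK$ put $dx=\bigwedge dx_i$ and $\dlog x=\bigwedge dx_i/x_i$. In this section $q$ is a power of $p$, $e_q=q^N(q-1)/2$, and multi-indices $\beta,\gamma$ run over $\{0,\dots,q-1\}^N$.

For a tuple $b=(b_j)$ of $q^N$ elements of $\bK$ define
$$W(b)=\det(\partial^{(\gamma)}b_j)_{\gamma,j}\,(dx)^{\otimes e_q},$$
where the $\partial^{(\gamma)}$ are the Hasse derivatives. This does not depend on $x$. Indeed, it is the wedge product of the elements $1\otimes b_j$ of $\bK\otimes_{\bK^q}\bK$, and the filtration by powers of the diagonal ideal identifies the determinant of this vector space with $(\wedge^N\Omega_\bK)^{\otimes e_q}$. The map $W$ is alternating and $\bK^q$-multilinear, and $W(gb)=g^{q^N}W(b)$. So on any normal model it takes sections of a line bundle $D$ to sections of $q^ND+e_qK$. The matrix $(\partial^{(\gamma)}x^\beta)$ is unitriangular, so
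\begin{equation}\label{W}
W\big((x^\beta)_\beta\big)=\Big(\prod_\beta x^\beta\Big)(\dlog x)^{\otimes e_q}.
\end{equation}

Let $v$ be a real valuation of $\bK$ which is trivial on $k_1$. We evaluate $v$ on rational sections of a line bundle by using a local generator at the centre of $v$. For a pluriform $\theta$ of weight $j$ we put $v(\theta)=v(\theta^{\otimes r})/r$, where $\theta^{\otimes r}$ is viewed as a rational section of $jL$.

Suppose that $v$ is divisorial, $x_1$ is a uniformizer, and $x_2,\dots,x_N$ lift a $p$-basis of the residue field. We then call $x$ \emph{adapted} to $v$. In this case $-v(\dlog x)$ is the log discrepancy of $v$, so $v(\dlog x)\le0$. We need this inequality for all valuations.

\begin{lemma}\label{approx}
For every real valuation $v$ of $\bK$ trivial on $k_1$, we have $\inf_xv(\dlog x)\le0$, where $x$ runs over all $p$-bases.
\end{lemma}

\begin{proof}
Suppose that the infimum is $\eta>0$. Let $\operatorname{Spec}R$ be an affine neighbourhood of the centre of $v$ on which $L$ is trivial. Fix a small $\delta>0$ with $1/\delta\in\mathbb N$, and a $p$-basis $f$ with $v(\dlog f)<\eta+\delta$. Multiplying by $p$-th powers, we may assume $f_i\in R$.

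\emph{Step 1: expansions at $v$.} Write $\partial_i=\partial/\partial f_i$. Replacing $f_i$ by $g$ multiplies $\dlog f$ by $f_i\partial_ig/g$. Hence $v(f_i\partial_ig)\ge v(g)-\delta$ for all $g\in\bK$. For $q=p$, the projection of $\bK=\bigoplus\bK^qf^\beta$ to the summand $\beta$ is $\prod_i(1-(f_i\partial_i-\beta_i)^{p-1})$. By iteration, for every $q$ the expansion $g=\sum g_\beta^qf^\beta$ satisfies
\begin{equation}\label{exp}
v(g_\beta^qf^\beta)\ge v(g)-Nq\delta.
\end{equation}
By multilinearity and \eqref{W}, every tuple $b$ then satisfies
\begin{equation}\label{Wv}
v(W(b))\ge\sum v(b_j)+\eta e_q-Nq^{N+1}\delta.
\end{equation}

\emph{Step 2: a divisorial valuation close to $v$.} Since $R$ is finite over $R^p$, there is $0\ne J_0\in R$ with $J_0g_\beta\in R$ for all $g\in R$ when $q=p$. Put $J=J_0^2$. The maps $g\mapsto g_\beta$ for $q=p$ preserve $J^{-1}R$. Hence $Jg_\beta\in R$ for all $g\in R$ and all $q$. Fix an integer $m$ larger than $2v(J)+2$, $\eta$, $4N+4$ and all $v(f_i)$.

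Consider the finitely generated $R[u]$-subalgebra of $\bK[u^{\pm1}]$ generated by
\begin{equation}\label{gens}
J^{-1}u^{\lceil v(J)/\delta\rceil}\qquad\text{and}\qquad gu^{-i}\quad\big(g\in R,\ 0\le i\delta\le\min\{v(g),m\}\big).
\end{equation}
The Gauss extension of $v$ with $v(u)=\delta$ is nonnegative on this algebra, so $u$ is not a unit. Let $v'$ be the valuation of a component of $\{u=0\}$ in its normalization, scaled so that $v'(u)=\delta$. The restriction of $v'$ to $\bK$ is trivial or divisorial, and
$$v'(J)\le v(J)+\delta,\qquad v'(g)\ge\max\{0,\min\{v(g),m\}-\delta\}\quad(g\in R).$$
We claim that
\begin{equation}\label{unif}
v'(g)\ge\big(1-(4N+4)\delta/m\big)v(g)\qquad(g\in R).
\end{equation}
We may assume $0<v(g)<\infty$. Put $l=\lfloor qm/(2v(g))\rfloor$ and expand $g^l=\sum g_\beta^qf^\beta$. By \eqref{exp},
$$v(Jg_\beta)\ge v(J)+\big(lv(g)-v(f^\beta)\big)/q-N\delta,$$
and the right side is at most $m$. So $v'(Jg_\beta)$ is at least the right side minus $\delta$. As $v'(f^\beta)\ge v(f^\beta)-Nq\delta$, we get $lv'(g)\ge lv(g)-(2N+2)q\delta$. Letting $q\to\infty$ gives \eqref{unif}.

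\emph{Step 3: comparison.} The residue field of $v'$ on $\bK(u)$ has transcendence degree $N$ over $\Fp$. So there are $N$ elements $y_ju^{-i_j}$ in \eqref{gens} with algebraically independent residues. Then $v'$ is a monomial valuation on $\Fp(y_1,\dots,y_N)$, and $v'(y_j)\le\min\{v(y_j),m\}$. The $v'$-completion of $\bK$ is finite over that of $\Fp(y)$. Choose a basis $z_1,\dots,z_h$ of it in $R$.

Let $x$ be a $p$-basis adapted to $v'$, or any $p$-basis if $v'$ is trivial on $\bK$. The $x^\beta$ form a $v'$-orthogonal basis of $\bK$ over $\bK^q$, so $W$ is $v'$-continuous. Norms on a finite-dimensional space over a complete field are equivalent. Hence each $x^\beta$ is a $v'$-limit of sums of terms $c^qb$ with
$$c\in\bK,\qquad b=J^qy^\gamma z_j\in R,\qquad v'(c^qb)\ge v'(x^\beta)-O(1),$$
where $O(1)$ is independent of $q$. Such elements $b$ satisfy
$$v(b)\ge v'(b)-q\delta-O(1),\qquad v'(b)\le(N+1)mq+O(1).$$
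For any tuple $b$ of them, $W(b)^{\otimes r}$ is a regular section of $e_qL$ on $\operatorname{Spec}R$, because $B\ge0$. So \eqref{Wv} and \eqref{unif} give
$$v'(W(b))\ge\sum v'(b_j)+(\eta-C\delta)e_q-O(q^N),$$
with $C$ depending only on $N$. By multilinearity and continuity, the same inequality holds for the tuple $(x^\beta)$. Now \eqref{W} gives $v'(\dlog x)\ge\eta-C\delta$. For small $\delta$ this is positive, which contradicts log canonicity.
\end{proof}

\subsection{Semipositivity}

\begin{proposition}\label{semipos}
There are a projective model $\sX\to S$ over $\Fp$ of $X\to\operatorname{Spec}k_1$, and Cartier divisors $\sL,\sA$ on $\sX$ with $\sL|_X=L$, such that the following holds if $L$ is nef. For every real valuation $v$ of $\bK$ trivial on $k_1$ and every $\varepsilon>0$, there is an effective $D\sim_\Q\sL+\varepsilon'\sA$ with $0<\varepsilon'<\varepsilon$ and $v(D)<\varepsilon$.
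\end{proposition}

\begin{proof}
If $k_1$ is finite, take $\sX=X$ and $\sA$ ample. Assume that $k_1$ is infinite. Choose $A$ such that $A$ and $A+L$ are very ample and some $0\ne\varphi\in H^0(A)$ vanishes on $B$ and on the singular locus. Fix $0\ne\psi\in H^0(A+L)$. Choose normal projective models $\sX\to S$ on which $A,L$ extend to Cartier divisors $\sA,\sL$, and an effective very ample divisor $H$ on $S$. Adding pullbacks from $S$, we may assume that $H^0(\sX,\sA)$ spans $H^0(X,A)$ over $k_1$, and that the inclusion $\omega_X^{[r]}\subseteq\sO_X(L)$ extends to $\omega_\sX^{[r]}\subseteq\sO_\sX(\sL)$.

\emph{Step 1: a filtration.} Let $R=\bigoplus_{a,b\ge0}R_{a,b}$ with $R_{a,b}=H^0(X,aA+bL)$. For $s\in R_{a,b}$, let $\deg s$ be the largest $\lambda$ such that $s$ lies in the $k_1$-span of $H^0(\sX,a\sA+b\sL-\lambda H)$. This is a multiplicative filtration. Put $\hdeg s=\lim_j\deg(s^j)/j$.

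Choose a $p$-basis of $k_1$ with poles only along $H$. It shows that $s$ lies in the $k_1^q$-span of $H^0(\sX,a\sA+b\sL-\lambda H)$ for some $\lambda\ge\deg s-Cq$ divisible by $q$, where $C$ is a constant. By $\bK^q$-multilinearity, every tuple $(s_j)$ in $R_{a,b}$ therefore satisfies
\begin{equation}\label{degW}
\deg\big(W(s)^{\otimes r}\big)\ge r\sum\deg s_j-rCq^{N+1}.
\end{equation}

The multiplicative semivaluations $w:R\to\mathbb R\cup\{\infty\}$ with $w\ge\deg$ on homogeneous elements form a compact space, and $\hdeg s=\min_ww(s)$ \cite[1.2.1 and 1.3.1]{Ber}. By Zorn's lemma there is a minimal closed subset $\sB$ on which this minimum is attained for every homogeneous $s$.

\emph{Step 2: an inequality on $\sB$.} Let $w\in\sB$. Let $f_0,\dots,f_N\in R_{a,0}$ satisfy $w(f_i)<\infty$, and assume that the $x_i=f_i/f_0$ form a $p$-basis. Put $\theta=(\dlog x)^{\otimes r}$, so that $\theta\prod f_i^r\in R$. We claim that
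\begin{equation}\label{theta}
w(\theta)\ge-2rC.
\end{equation}
Fix $\delta>0$ and a small open neighbourhood $U\subseteq\sB$ of $w$ on which the value of each $f_i$ varies by less than $\delta$. By minimality there is a homogeneous $g$ whose minimum on $\sB$ is finite and is attained only in $U$, say at $w'$. Put $h_i=g^jf_i$. For $j\gg0$, compactness of $\sB\setminus U$ gives $\hdeg h_i\ge w'(h_i)-\delta$.

The sections $s_\beta=h_0^{Nq}x^\beta$ are monomials of degree $Nq$ in the $h_i$. Hence $\deg s_\beta\ge w'(s_\beta)-Nq\delta-o(q)$. By \eqref{W}, $W(s)^{\otimes r}=\theta^{e_q}\prod s_\beta^r$. Apply $w'$, use \eqref{degW}, and let $q\to\infty$. We get $w'(\theta)\ge-2rC-2rN\delta$. Shrinking $U$ and $\delta$ proves \eqref{theta}.

\emph{Step 3: using log canonicity.} Let $w\in\sB$ with $w(\varphi\psi)<\infty$. It defines a point $\xi$ of $\{\varphi\psi\ne0\}$ and a real valuation $v_w$ of its residue field, trivial on $k_1$. We claim that $\inf v_w(\dlog x)\le0$, where $x$ runs over the $p$-bases consisting of units at $\xi$.

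If $\xi$ is the generic point, this is Lemma \ref{approx}. Otherwise $\xi$ is a regular point outside $B$. Choose $x$ such that $dx$ generates $\omega_X$ at $\xi$, with $x_1\in\mathfrak m_\xi$ and the other $x_i$ units. If $v_w$ is trivial, replace $x_1$ by $x_1+1$. If not, replace it by $x_1+y^{pj}$, where $y$ is a unit at $\xi$ with $v_w(y)>0$ and $j\gg0$. This proves the claim.

Choose $s_0\in R_{1,0}$ and $s_1\in R_{1,1}$ not vanishing at the centre of $v_w$. Then $w(s_0)\ge0$, and the claim and \eqref{theta} give $w(s_1/s_0)\ge-2rC$. It follows that $w\ge-2rCb$ on $R_{a,b}$. Hence
$$\hdeg(s\varphi\psi)\ge-2rC(b+1)\qquad\text{for all }s\in R_{a,b}.$$
Replace $\sL$ by $\sL+C'H$ with $C'>2rC$. Then some power of $s\varphi\psi$ is a $k_1$-linear combination of global sections on $\sX$.

Now let $v$ and $\varepsilon$ be given. As $L$ is nef, there is $s\in R_{a,b}$ with $a/b<\varepsilon$ and $v(s)=0$. Applying the above to $s^l$, we get an effective $\Q$-divisor $D'\sim_\Q(la+2)\sA+(lb+1)\sL$ with $v(D')\le v(\varphi\psi)$. Take $D=D'/(lb+1)$ with $l\gg0$.
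\end{proof}

\subsection{Torsion}

We use the asymptotic test ideals $\tau(\|D\|)$ of big divisors $D$ on a smooth projective variety over an algebraically closed field. They have the following properties \cite{Mus}.

$\bullet$ $\tau(\|2D\|)\subseteq\tau(\|D\|)^2$, and $\tau(\|D\|)\subseteq\tau(\|D+A\|)$ for $A$ ample.

$\bullet$ $\tau(\|D\|)$ is trivial at a scheme point where some effective $D'\sim_\Q D$ has order less than $1$.

$\bullet$ $\tau(\|D\|)\otimes\sO(D+H)$ is globally generated for a divisor $H$ independent of $D$.

\begin{theorem}\label{torsion}
Let $(X,B)$ be a projective lc pair over a field $k$ of characteristic $p>0$, with $K_X+B$ nef. Let $k'\supseteq k$ be uncountable and algebraically closed, and let $Y$ be the normalization of a component of $(X_{k'})_{\mathrm{red}}$. Then the pullback of $K_X+B$ to $Y$ has property \textup{(T)}.
\end{theorem}

\begin{proof}
\emph{Step 1: reductions.} The pair descends to a pair $(X_1,B_1)$ over a finitely generated field $k_1$, and this pair is lc. Indeed, a coefficient greater than $1$ on a birational model of $X_1$ would persist after base change to $k$ and normalization, because the conductor is effective. Let $L,\sX,\sL,\sA$ be as in Proposition \ref{semipos} for $(X_1,B_1)$.

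Let $C\subseteq Y$ be a reduced curve with $L\cdot C=0$, and let $C_i$ be the normalizations of its components. Choose a finitely generated field $k_2\supseteq k_1$ over which $Y$, $C$, the $C_i$ and the points over $\operatorname{Sing}C$ are defined. We may assume that $k_2$ is finite over $\Fp(t_1,\dots,t_d)$ with $d\ge1$.

Let $k_3$ be an algebraic closure of $\Fp(a_1,b_1,\dots,a_d,b_d)$. Setting $t_i=a_iu+b_i$ embeds $k_2$ in the function field $\bk$ of a smooth projective curve $T$ over $k_3$. This is restriction to the generic line, so the height on $\bk$ restricts on $\Fp(t_1,\dots,t_d)$ to a multiple of the degree. Considering minimal polynomials, we obtain Northcott's property: a projective space has only finitely many $k_2$-points of bounded height. We now regard $Y$ as a variety over $\bk$.

\emph{Step 2: test ideals.} Choose a smooth projective $k_3$-variety $\sX'$ with morphisms to $T$ and $\sX$, whose generic fibre $Y'$ over $T$ is an alteration of $Y$. Let $\sA'$ be ample on $\sX'$. By Proposition \ref{semipos}, $t\sL+\sA'$ is big for all $t>0$. Put $\tau_t=\tau(\|t\sL+\sA'\|)$. The same proposition, applied to the order at a closed point of $Y'$, shows that $\tau_t$ is trivial on $Y'$. Moreover $\tau_{2t}\subseteq\tau_t^2$, and $\tau_t\otimes\sO(t\sL+\sH)$ is globally generated for a fixed $\sH$. So every normalized curve $\Gamma\to\sX'$ dominating $T$ satisfies
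\begin{equation}\label{horiz}
0\le\operatorname{length}(\sO_\Gamma/\tau_t\sO_\Gamma)\le(t\sL+\sH)\cdot\Gamma.
\end{equation}
In particular $\sL\cdot\Gamma\ge0$.

\emph{Step 3: $L$ is torsion on $C_i$.} Over a finite extension of $\bk$, take a smooth curve mapping to $Y'$ and covering $C_i$, and a regular model of it mapping to $\sX'$. On this surface there is an effective vertical $\Q$-divisor $\Phi$ such that $\sL+\Phi$ has degree zero on all vertical curves. By Step 2, $\sL+\Phi$ is nef. Its self-intersection is a negative multiple of the N\'eron--Tate height of the class of $L$ in the Jacobian \cite[Chapter 11]{Lang}, so this height is zero. Hence the multiples of $L|_{C_i}$ are $k_2$-points of bounded height, and $L|_{C_i}$ is torsion. Replace $L$ by a multiple, and choose trivializations $\sigma_i$ of $L|_{C_i}$ over $k_2$.

\emph{Step 4: a flat metric.} Fix an absolute value on $\overline\bk$ extending that of a closed point of $T$. The model $\sX'$ gives continuous metrics $\|\cdot\|$ on $\sL$ and $\sH$ over $Y'(\overline\bk)$. Let $s_{t,j}$ be finitely many sections generating $\tau_t\otimes\sO(t\sL+\sH)$, and put
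$$u_t=\tfrac1t\log\max_j\|s_{t,j}\|.$$
As $t$ runs over the powers of $2$, the functions $u_t$ decrease. By \eqref{horiz} their limit $u_\infty$ is finite everywhere. Define a metric on $L$ by $\|\cdot\|'=e^{-u_\infty}\|\cdot\|$.

Let $Z$ be a smooth connected projective curve over $\overline\bk$ mapping to $Y'$, and let $\sigma$ trivialize $L|_Z$. We claim that $\|\sigma\|'$ is constant. The function $g=-\log\|\sigma\|'$ is the decreasing limit of the continuous functions $g_t=\frac1t\log\max_j\|s_{t,j}/\sigma^t\|$. All the sections $s_{t,j}/\sigma^t$ lie in the finite-dimensional space $H^0(Z,\sH)$. Let $z,z'$ be points of $Z$, and let $U$ be a neighbourhood of $z$. On this space, evaluation at $z'$ is a linear combination of evaluations at finitely many points of $U$. So $g(z')\le\sup_Ug\le\sup_Ug_t$. Shrinking $U$ and then letting $t\to\infty$ gives $g(z')\le g(z)$, which proves the claim. By chains of curves, the claim extends to any connected projective scheme $Z$.

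\emph{Step 5: gluing.} Let $Y''$ be an irreducible component of $Y'_{\overline\bk}$. As $Y_{\overline\bk}$ is normal, the finite part of the Stein factorization of $Y''\to Y_{\overline\bk}$ is universally open. So every connected component of $C_i\times_YY''$ surjects onto $C_i$. By Step 4, the maximum $m_i$ of $\|\sigma_i\|'$ on the fibre over $c\in C_i$ is independent of $c$.

If $c\in C_i$ and $c'\in C_j$ have the same image in $C$, then $|\sigma_i(c)/\sigma_j(c')|=m_i/m_j$. Hence the product of these ratios around any loop of the dual graph of $C$ has absolute value $1$ at every place. It lies in $k_2$, so it is a root of unity by Northcott's property. Thus $L$ is torsion on the seminormalization of $C$, and therefore on $C$.
\end{proof}

\section{Jets and null divisors}

In this section we construct the divisor from which the Riemann--Roch argument will start.

\subsection{Seshadri constants when the cotangent sheaf is small}

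\begin{setting}\label{small}
Let $Z$ be a normal projective variety of dimension $m\ge2$, and let $M$ be an ample $\Q$-divisor with $M^m=v^m$, $v\ge1$. Assume that $\mu_{\max}(\Sym^j\Omega_Z)\le j$ with respect to $M^{m-1}$ for all $j$. For a smooth point $x$, let $B_x(t)$ be the intersection of all effective $D\sim_\Q M$ with $\mult_xD\ge t$.
\end{setting}

\begin{lemma}\label{diff}
There is an integer $\Lambda>1$, depending only on $m$, with the following property. Let $x$ and $y$ each be a generic point, let $0<t<v/\Lambda$ be rational, and assume $y\in B_x(t)$. Then every effective $D\sim_\Q M$ with $\mult_xD\ge\Lambda t$ has $\mult_yD>\Lambda t/2$.
\end{lemma}

\begin{proof}
Choose an integer $\lambda>1$ with
\begin{equation}\label{lambda}
(1+2/\lambda)^m<(1-1/\lambda)^m+2^{-m}.
\end{equation}
Put $\Lambda=2\lambda^2$, $a=\lambda^2t$ and $a'=a-\lambda t=(1-1/\lambda)a$. Below, $l$ is large and divisible.

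Let $r(l,j)$ be the rank of $H^0(lM)\to\sO_z/\mathfrak m_z^j$. It is the same for all generic points $z$. The limit $f(b,c)=\lim r(bl,cl)/l^m$ exists, being proportional to a difference of two volumes. It is positive for $b,c>0$, homogeneous of degree $m$, and nondecreasing in each variable. Let $V=H^0(lM)$, and let $r'$ be the rank of
$$V\to\sO_x/\mathfrak m_x^{a'l}\oplus\sO_y/\mathfrak m_y^{al}.$$

We first bound $r'$ from above. Let $V'=H^0(\lambda lM)$, and let $S\subseteq V'\otimes V$ consist of the sections on $Z\times Z$ that vanish to order $al$ along the diagonal of the smooth locus. Let $\mathcal Q$ be the image of $V\otimes\sO_Z$ in the reflexive sheaf of jets of $lM$ of order less than $al$. It has rank $r(l,al)$, and $\mu_{\max}(\mathcal Q)\le lM^m+al\le2lM^m$. By \eqref{LS},
$$\operatorname{codim}S\le h^0(\mathcal Q(\lambda lM))\le(1+o(1))(1+2/\lambda)^m\,r(l,al)\dim V'.$$
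The codimension of $S_z=\{g(z,\cdot):g\in S\}\subseteq V$ is the same for all generic $z$. Evaluating at $\dim V'$ generic points that impose independent conditions on $V'$ shows that this codimension is at most $\operatorname{codim}S/\dim V'$.

For $g\in S$, the section $g(y,\cdot)$ vanishes to order $al$ at $y$. It also vanishes to order $a'l$ at $x$. Indeed, a Taylor coefficient of $g$ at $x$ in the second variable, of order less than $a'l$, is an element of $V'$ of multiplicity at least $\lambda lt$ at $x$. So it vanishes at $y\in B_x(t)$. Therefore
$$r'\le(1+2/\lambda)^mf(1,a)l^m+o(l^m).$$

Now suppose $\mult_xD\ge2a$ and $\mult_yD\le a$. Let $s$ be the section with divisor $lD/2$. The subspace $s\cdot H^0(lM/2)$ of $V$ maps to zero at $x$, and has rank at least $r(l/2,al/2)$ at $y$. Hence
$$r'/l^m+o(1)\ge f(1,a')+f(\tfrac12,\tfrac a2)\ge\big((1-1/\lambda)^m+2^{-m}\big)f(1,a).$$
This contradicts \eqref{lambda}.
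\end{proof}

The gap argument of \cite{EKL} now applies. We write $\varepsilon(M;z)$ for the Seshadri constant.

\begin{proposition}\label{sesh}
There is a constant $c_m$ such that the following holds in Setting \ref{small}. For a generic point $z$, either $\varepsilon(M;z)\ge v/c_m$, or there is a subvariety $Y\ni z$ of dimension $0<d<m$ with $M^d\cdot Y\le c_mv^d$.
\end{proposition}

\begin{proof}
Choose rational numbers $t_i=\Lambda^it_0$, $0\le i\le m-1$, with $v/2<t_{m-1}<v$. Counting sections shows that $B_z(t_i)\ne Z$. If $\varepsilon(M;z)<t_0$, then $B_z(t_0)$ contains a curve through $z$. Choose components $Y_0\subseteq\dots\subseteq Y_{m-1}$ of the sets $B_z(t_i)$ containing this curve. Two consecutive ones agree, say $Y=Y_i=Y_{i+1}$, of dimension $d$.

A very general point of $Y$ is generic in $Z$, because $z\in Y$. By Lemma \ref{diff}, all the divisors defining $B_z(t_{i+1})$ have multiplicity at least $t_{i+1}/2$ along $Y$. Since $Y$ is a component of their intersection, B\'ezout's inequality gives $(t_{i+1}/2)^{m-d}M^d\cdot Y\le v^m$.
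\end{proof}

\subsection{A projective bundle over $X\times X$}

The bundle $Z$ and the determinant in the next proof are adapted from \cite{OA1,OA2}; see also \cite{Jet1,Jet2}.

\begin{proposition}\label{null}
Let $X$ be a normal projective variety of dimension $n\ge2$, and let $L$ be a nef Cartier divisor with \textup{(T)} and $\nu(L)=n-1$. Assume that $\Omega_X$ is strongly $L^{n-1}$-semistable of degree zero. Then on some normal projective birational model over $X$ there are nef null Cartier divisors $N_1,N_2$ with \textup{(T)} and a nonzero effective divisor $G\sim N_1-N_2$.
\end{proposition}

\begin{proof}
Suppose not. Flattening and taking norms, we obtain the following.

\smallskip
\noindent$(*)$ No such triple $(N_1,N_2,G)$ exists on any normal projective variety that is generically finite and surjective over $X$.
\smallskip

\emph{Step 1: $L$ is big on every proper subvariety through a generic point.} Otherwise there is a covering family of proper subvarieties on which $L$ is not big. Cutting down its parameter space, we get a family $W\to T$ with $W$ generically finite over $X$ and $\dim T>0$. Let $N$ be the pullback of an effective very ample divisor on $T$. Then $N+tL$ is not big on the general fibre, so it is not big. By Lemma \ref{num}(1), $N$ is null. The triple $(N,0,N)$ contradicts $(*)$.

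\emph{Step 2: polarizations.} Fix an ample Cartier divisor $A$. The letter $C$ denotes constants depending only on $X,L,A$. We choose integers $a\ll b\ll s$, in this order. Put
$$P=sL+s^{1-n}A.$$
Then $1\le P^n\le C$. By Step 1, every proper positive-dimensional subvariety through a generic point has $P$-degree at least $s$.

Let $\beta$ be a product of $n-1$ divisors, each equal to $P$ or $P+bL$. It is a positive multiple of $L^{n-1}$ plus other monomials in $L$ and $A$, with coefficients between $0$ and $C/s$. The sheaf $\Sym^j\Omega_X$ is $L^{n-1}$-semistable of degree zero, and it embeds in a sum of copies of $\sO(CjA)$. Hence
\begin{equation}\label{slope}
\mu_{\max,\beta}(\Sym^j\Omega_X)\le Cj/s.
\end{equation}
So Proposition \ref{sesh} applies to $(X,P)$, and its second alternative is excluded. Thus $\varepsilon(P;y)\ge1/c_n$ for generic $y$. It follows that every effective Weil divisor $D$ on $X$ satisfies
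\begin{equation}\label{mult}
\mult_yD\le C\,D\cdot P^{n-1}.
\end{equation}

Let subscripts $1,2$ denote pullbacks from the factors of $X\times X$. Let
$$\pi:Z=\PP(\sO(L_1)\oplus\sO(L_2))\to X\times X,\qquad m=\dim Z=2n+1.$$
The tautological class $\xi$ is nef, and $\xi\sim L_1+\Sigma_1\sim L_2+\Sigma_2$ for two disjoint sections $\Sigma_1,\Sigma_2$. The class $\xi$ has (T). Indeed, a connected $\xi$-trivial curve is either disjoint from $\Sigma_1$ or contained in it, and then $\xi$ restricts to it as $L_1$ or $L_2$ respectively. Put $M=P_1+P_2+b\xi$ and $M_i=P_1+P_2+bL_i$. Then $M$ is ample, and
\begin{equation}\label{push}
\pi_*(M^{j+1})=b\sum_{i=0}^jM_1^i\cdot M_2^{j-i}.
\end{equation}
In particular $b\le M^m\le Cb$.

We check that $(Z,M)$ satisfies Setting \ref{small}. The sheaf $\Omega_Z$ embeds in $\Omega_Z(\log(\Sigma_1+\Sigma_2))$, which is an extension of $\sO_Z$ by $\pi^*\Omega_{X\times X}$. So it suffices to bound the maximal slope of $\pi^*(\Sym^{j_1}\Omega_X\boxtimes\Sym^{j_2}\Omega_X)$ for $j_1+j_2\le j$. Its maximal destabilizing subsheaf is saturated and invariant under the fibrewise $\mathbb G_m$-action. So it is pulled back from $X\times X$. By \eqref{push}, its degree is computed on the classes $\beta$ in general fibres of the two projections. By \eqref{slope}, its slope is at most $Cbj/s\le j$.

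\emph{Step 3: $\varepsilon(M;z)\le a$ for generic $z$.} Suppose not. For $l$ large and divisible, $H^0(lM)$ then surjects onto $\sO_z/\mathfrak m_z^{al}$, a space of dimension $R\sim(al)^m/m!$. Choose $R$ eigensections for $\mathbb G_m$ that give a basis of this space. Their jet determinant $\sigma$ is a nonzero semi-invariant section of the determinant of the jet sheaf. So its divisor is $\pi^*D$ plus nonnegative multiples of $\Sigma_1$ and $\Sigma_2$, for an effective Weil divisor $D$ on $X\times X$. The slope bound gives
$$\pi^*D\cdot M^{m-1}\le R(lM^m+al)\le2RlM^m\le CRlb.$$
Let $y$ be very general, and put $D_y=D|_{X\times\{y\}}$. By \eqref{push}, $D_y\cdot P^{n-1}\le CRl$.

Over the diagonal, $Z$ is a trivial $\PP^1$-bundle. Let $\Delta\cong X$ be a constant section there, disjoint from $\Sigma_1\cup\Sigma_2$. We have $M|_\Delta=2P+bL$. On the smooth locus, the conormal bundle $\mathcal N$ of $\Delta$ is an extension of $\sO_X$ by $\Omega_X$. Let $z_0\in\Delta$ lie over $(y,y)$. By \eqref{slope} and \eqref{LS}, the rank of $H^0(lM)\to\sO_{z_0}/\mathfrak m_{z_0}^{2al}$ is at most
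$$\sum_{j<2al}h^0\big(X,\Sym^j\mathcal N\otimes\sO(l(2P+bL))\big)\le C(al)^{n+1}l^n.$$
This is at most $R/2$, since $a$ is large. After a change of basis, at least $R/2$ of our sections therefore vanish to order $2al$ at $z_0$. Their columns in the jet matrix vanish to order $al$. Hence
$$\mult_yD_y\ge\mult_{z_0}\sigma\ge Ral/2.$$
For large $a$ this contradicts \eqref{mult}.

\emph{Step 4: subvarieties of small degree.} As $b$ is large, Step 3 and Proposition \ref{sesh} give a subvariety $Y\ni z$ of dimension $0<d<m$ with
$$M^d\cdot Y\le Cb^{d/m}<b.$$
Let $Y'=\pi(Y)$. Under either projection to $X$, the image of $Y'$ and a very general fibre pass through generic points of $X$. So by Step 2, the $(P_1+P_2)$-degree of $Y'$ is at least $1$, and it is at least $s$ unless all these images and fibres have dimension $0$ or $n$. If $Y=\pi^{-1}(Y')$, then $M^d\cdot Y\ge b$ by \eqref{push}. Hence $Y\to Y'$ is generically finite, and $d$ is $n$ or $2n$.

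If $d=2n$, replace $Y$ by a component of a general fibre over the second factor. This does not increase its degree. In all cases we now have $\dim Y=n$ and $M^n\cdot Y<b$, and by symmetry we may assume that $Y$ dominates the first factor. Since
$$bs^{n-1}\,\xi\cdot L_1^{n-1}\cdot Y\le M^n\cdot Y<b,$$
the divisor $\xi$ is null on $Y$ with respect to $L_1$. Hence so are $L_1$ and $L_2$. Applying $(*)$ to $(\xi,L_i,\Sigma_i)$ on the normalization of $Y$, we see that $Y$ misses $\Sigma_1\cup\Sigma_2$. Thus $L_1\sim L_2$ on $Y$, so $Y$ is not contracted by the second projection. Consequently $d=n$, no replacement was made, and $Y$ dominates both factors.

\emph{Step 5: degenerating $Y$.} Since $Y$ contains a generic point, it moves in a family covering $Z$ whose general members have the same properties. Restrict to a general curve in the parameter space and normalize. We obtain a normal projective $(n+1)$-fold $W$, a fibration $g:W\to T$ over a smooth curve, and maps $\pi_1,\pi_2:W\to X$. The maps $(\pi_1,g)$, $(\pi_2,g)$ and $(\pi_1,\pi_2)$ are generically finite onto their images, and $L_1-L_2$ is linearly equivalent to a $g$-vertical divisor. Write
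$$L_1-L_2\sim_\Q g^*N+E,$$
where $E\ge0$ is vertical and its support contains no whole fibre.

Suppose $E\neq0$. Let $h:W\to\overline W$ be the birational part of the Stein factorization of $(\pi_1,g)$. Since $-E$ is $h$-nef, $\operatorname{Supp}E$ is a union of fibres of $h$. The fibres of $\overline W\to T$ are connected. So one of them has a component that meets $h(\operatorname{Supp}E)$ without being contained in it. The strict transform $\Gamma$ of this component is generically finite and surjective over $X$ via $\pi_1$. On its normalization, $L_1-L_2\sim_\Q E|_\Gamma$ is effective and nonzero, and so $L_2$ is null. This contradicts $(*)$.

Thus $L_1-L_2\sim_\Q g^*N$. Intersecting with general fibres of $\pi_1$ and of $\pi_2$ gives $\deg N\le0$ and $\deg N\ge0$. So $L_2$ has degree zero on a very general fibre of $\pi_1$. The image of this fibre under $\pi_2$ contains an $L$-trivial curve through a generic point, contrary to Step 1.
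\end{proof}

\section{Proof of abundance when $\nu=n-1$}

We prove a Riemann--Roch inequality (Proposition \ref{key}), deduce Theorem \ref{intro3}, and then pass to arbitrary fields.

\subsection{A key inequality}

\begin{setting}\label{set}
Let $X$ be a normal projective variety of dimension $n\ge2$, and let $L$ be a nef Cartier divisor. Assume that

\noindent(1) $\nu(L)=n-1$ and $K_X\cdot L^{n-1}=0$,

\noindent(2) $X$ is not covered by $L$-trivial curves,

\noindent(3) there is an effective Cartier divisor $G$ with $G\cdot L^{n-1}=G^2\cdot L^{n-2}=0$, and $\nu(L)=n-2$ on some component of $G$.

\noindent Using resolution of two-dimensional local rings \cite{Lip}, fix a projective birational morphism $V\to X$, with $V$ normal, such that $V$ is smooth over the complement of a subset of codimension at least $3$ in $X$.
\end{setting}

A subset of $V$ is \emph{negligible} if $\nu(L)\le n-3$ on every component of its closure. A prime divisor $D$ is \emph{relevant} if $\nu(L|_D)=n-2$. We write $D^\nu$ for its normalization.

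Below, $U$ is a smooth open subset of $V$ with negligible complement, which we shrink as needed. Intersection with $L^{n-2}$ is well defined on $\mathrm{CH}_{n-2}(U)$. So we have numbers $(D,D')=D\cdot D'\cdot L^{n-2}$ for Weil divisors, and we write $\ch_2(\sF)$ for $\ch_2(\sF)\cdot L^{n-2}$ when $\sF$ is coherent on $U$. Divisors and vector bundles on $U$ extend to Cartier divisors and vector bundles on a modification of $V$ which is an isomorphism over $U$. This gives the following two facts.

\smallskip
\noindent(H) By the Hodge index theorem, the pairing is negative semidefinite on null divisors. In particular, a null divisor of square zero is orthogonal to all null divisors.

\noindent(B) If $\sF$ is torsion-free on $U$ and strongly $L^{n-1}$-semistable of degree zero, then $\ch_2(\sF)\le0$.
\smallskip

For (B), note that $\ch_2(\sF)\le\ch_2(\sF^{**})$, and that $\sF^{**}$ is locally free outside a negligible set. Then apply Theorem \ref{bog} on a smooth alteration, and use (H).

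\begin{lemma}\label{contract}
There is a proper birational morphism $\rho:U\to Y$ to a smooth separated algebraic space, with $L$-trivial fibres, such that $\sE=\rho^*\Omega_Y$ and $K_\rho=\rho^*K_Y$ satisfy the following.

\textup{(1)} Every $\rho$-exceptional divisor is null and orthogonal to all pullbacks from $Y$.

\textup{(2)} $\frac32(K_\rho,K_\rho)-\ch_2(\sE)=(K_U^2+c_2(U))\cdot L^{n-2}$.

\textup{(3)} $(K_\rho,D)\ge0$ for every relevant $D$.
\end{lemma}

\begin{proof}
First let $\rho$ be any proper birational morphism to a smooth $Y$ with $L$-trivial fibres. An exceptional prime divisor $E$ is covered by $L$-trivial curves, so it is null. If it is relevant, then by Lemma \ref{num}(2), $L^{n-2}$ is on $E^\nu$ a positive multiple of the generic fibre of $E^\nu\to\rho(E)$. This proves (1).

It also proves the following. If $S\subset U$ is a non-negligible subvariety of dimension $n-2$, then $\dim\rho(S)=n-2$, and every subvariety dominating $\rho(S)$ is non-negligible. Indeed, the fibre of $\rho$ over the generic point of $\rho(S)$ is a point or a connected curve. An exceptional divisor containing a non-negligible subvariety is relevant, and then all its multisections are non-negligible. So the property passes from each component of this curve to its neighbours.

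The identity satisfies (2). Among all $\rho$ satisfying (2), choose one for which the integer $(K_\rho,K_\rho)\le0$ is maximal. Suppose $(K_\rho,D)<0$ for a relevant $D$. Then $D$ is not exceptional. Put $D_Y=\rho(D)$ and $D^*=\rho^*D_Y$. The divisors $D^*$ and $K_\rho$ are null and not orthogonal. So $(D^*,D)=(D^*,D^*)<0$ by (H). Adjunction on $Y$ gives, over $U$,
$$K_{D^\nu}+\Theta\sim(K_\rho+D^*)|_{D^\nu}.$$
Here $\Theta$ is the conductor of $D_Y$, up to divisors contracted by $\rho$, which are negligible. Hence $K_{D^\nu}\cdot L^{n-2}<0$. By Lemma \ref{ss}, $D^\nu$ is covered by $L$-trivial curves.

Let $\Gamma$ be the generic fibre of the nef reduction $D^\nu\dashrightarrow Z$. By Lemma \ref{num}(2), it is a positive multiple of $L^{n-2}$. So it misses all negligible subsets, and $K_\rho\cdot\Gamma$ and $D^*\cdot\Gamma$ are negative integers. Since $\deg K_\Gamma\ge-2$, we get
$$K_\rho\cdot\Gamma=D^*\cdot\Gamma=-1,\qquad\Theta\cdot\Gamma=0,\qquad\Gamma\cong\PP^1_{k(Z)}.$$
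Thus $D_Y$ has an open subset $Z^\circ\times\PP^1$, with $Z^\circ\subseteq Z$ smooth, whose normal bundle is $\sO(-1)$. Shrink $Z^\circ$ so that $\rho$ is an isomorphism at the generic point of each fibre. The preimage in $D^\nu$ of the complement $D_Y\setminus(Z^\circ\times\PP^1)$ misses $\Gamma$, so it is negligible. By the second paragraph, its preimage in $U$ is negligible too. Remove it, so that $D_Y=Z^\circ\times\PP^1$.

By the contraction criterion of Moishezon and Artin \cite[Corollary 6.11]{Art}, $Y$ is now the blow-up of a smooth separated algebraic space $Y'$ along $Z^\circ$, with exceptional divisor $D_Y$. The composite $\rho':U\to Y'$ has $L$-trivial fibres. We have $K_\rho=K_{\rho'}+D^*$ and $\Omega_{Y/Y'}\cong\sO_{D_Y}(2D_Y)$. Using (1) for $\rho'$, we get
$$(K_\rho,K_\rho)=(K_{\rho'},K_{\rho'})+(D^*,D^*),\qquad\ch_2(\sE)=\ch_2(\rho'^*\Omega_{Y'})+\tfrac32(D^*,D^*).$$
So $\rho'$ satisfies (2), and it contradicts maximality.
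\end{proof}

\begin{lemma}\label{square}
In Lemma \ref{contract} we have $(K_\rho,K_\rho)=0$.
\end{lemma}

\begin{proof}
We first show that every prime divisor $D$ which is not $\rho$-exceptional satisfies
\begin{equation}\label{psef}
(K_V+2nL,D)\ge0.
\end{equation}
If $D$ is null, this follows from Lemma \ref{contract}(3), because $K_V-K_\rho$ is effective and exceptional. Suppose that $L|_D$ is big and \eqref{psef} fails. Cut $D$ by $n-2$ general members of a multiple of $tL+A$, where $A$ is ample on $X$ and $t\gg0$. The resulting curves lie in the smooth locus of $V$. By Theorem \ref{MM}, an $L$-trivial curve passes through a general point of $D$. By Setting \ref{set}(2), the $L$-trivial curves sweep out countably many proper subvarieties, each covered by such curves. So $D$ is one of them, which contradicts the bigness of $L|_D$.

Next extend $K_\rho$ to a Cartier divisor on a normal modification $V'$ of $V$ which is an isomorphism over $U$. Let $A'$ be ample on $V'$, and let $\varepsilon>0$ be rational. By Lemma \ref{num}(1), for $t_0\gg0$ a multiple of $K_\rho+\varepsilon A'+t_0L$ is linearly equivalent to a big effective Cartier divisor $N$. We have $(N,D)>0$ for every relevant $D$. So $N+tL$ is big on each non-negligible prime divisor for $t\gg0$.

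Let $E$ be a relevant $\rho$-exceptional divisor, with ideal $\sI$ on $V'$. Apply Lemma \ref{coh}(2) to $\sI$ and to $\sI\otimes\sO_N$, and use the sequences
$$0\to\sI((m-1)N+tL)\to\sI(mN+tL)\to\sI\otimes\sO_N(mN+tL)\to0.$$
We find that for all large $m$,
$$h^1(\sI(mN+tL))\le Ct^{n-2}+O_m(t^{n-3}),$$
with $C$ independent of $m$. On the other hand, Riemann--Roch and Lemma \ref{coh}(1) give
$$h^0(E,mN+tL)\ge\big(m(N,E)-C'\big)\frac{t^{n-2}}{(n-2)!}-O_m(t^{n-3}).$$
So for $t\gg m\gg0$, a general member of $|mN+tL|$ contains none of the finitely many such $E$. By \eqref{psef} and Lemma \ref{contract}(1),
$$0\le(K_V+2nL,K_\rho+\varepsilon A')=(K_\rho,K_\rho)+O(\varepsilon).$$
Let $\varepsilon\to0$ and use (H).
\end{proof}

\begin{proposition}\label{key}
In Setting \ref{set} we have
$$\chi(V,tL)=ct^{n-2}+O(t^{n-3})\qquad\text{with }c\ge0.$$
If $c=0$, then there is a relevant prime divisor $D$ with $K_{D^\nu}\cdot L^{n-2}\ge0$.
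\end{proposition}

\begin{proof}
We use Riemann--Roch for singular varieties \cite[Theorem 18.3]{Ful}. The Todd class of $V$ restricts to the usual one on the smooth locus. Since $L^n=K_V\cdot L^{n-1}=0$, the expansion holds with
$$12(n-2)!\,c=(K_U^2+c_2(U))\cdot L^{n-2}=-\ch_2(\sE),$$
by Lemmas \ref{contract} and \ref{square}. The sheaf $\sE$ agrees with $\Omega_V$ outside null divisors. So by Lemma \ref{ss} it is strongly semistable of degree zero, and (B) gives $c\ge0$.

Some relevant component $D$ of the pullback of $G$ is not $\rho$-exceptional. Otherwise $G$ would be orthogonal to all pullbacks from $Y$ by Lemma \ref{contract}(1), and to all exceptional divisors by (H). It would then be orthogonal to an ample divisor, contrary to Setting \ref{set}(3).

Assume $c=0$. Shrink $U$ so that $D^\nu$ is smooth over it, and let $\iota$ be the map from $D^\nu$ to $V$. The natural map $F^{e*}\sE\to\iota_*F^{e*}\Omega_{D^\nu}$ is surjective at the generic point of $D$, so its cokernel has $\ch_2\ge0$. Its kernel $\sE_e$ differs from $F^{e*}\sE$ only along the null divisor $D$, so (B) applies to it. By Grothendieck--Riemann--Roch for $\iota$,
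$$0\ge\ch_2(\sE_e)\ge p^{2e}\ch_2(\sE)-\ch_2(\iota_*F^{e*}\Omega_{D^\nu})=-p^eK_{D^\nu}\cdot L^{n-2}+O(1).$$
Letting $e\to\infty$ finishes the proof.
\end{proof}

\subsection{A special case}

We need one fact about surfaces. It belongs to the circle of ideas of \cite{Mum,Tot}.

\begin{lemma}\label{surface}
Let $S$ be a normal projective surface over any field of characteristic $p$. Let $G\ne0$ be an effective Cartier divisor such that $\sO_G(G)$ is torsion and $K_S\cdot G=0$. Then $\kappa(G)\ge1$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the section defining $G$, and let $\tau$ trivialize $\sO_G(mG)$. For a power $q$ of $p$, the $q$-th powers of local lifts of $\tau$ glue to a trivialization $\tau_q$ of $\sO_{qG}(qmG)$. Put $c_1=1$. Inductively choose a power $q_i\ge c_i$ of $p$, and put $c_{i+1}=c_i+mq_i$.

Fix $l$ and put $j=mq_l$. For $i\le l$, both $j$ and $a_i=c_l-c_i$ are divisible by $mq_i$. The section $\sigma^{a_i}\tau_{q_i}^{(j-a_i)/(mq_i)}$ of $\sO(jG)$ is defined on $(a_i+q_i)G\supseteq c_lG$. These $l$ sections are linearly independent on $c_lG$, since their orders $a_i<c_l$ are distinct. By Riemann--Roch and duality,
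$$h^0(jG)\ge l+h^0((j-c_l)G)-h^1((j-c_l)G)\ge l+\chi(\sO_S)-h^0(K_S).$$
The right side is unbounded.
\end{proof}

\begin{theorem}\label{special}
Let $L$ be a nef Cartier divisor with \textup{(T)} on a normal projective variety $X$ of dimension $n$. Assume $\nu(L)=n-1$ and $K_X\cdot L^{n-1}\le0$. Then $\kappa(L)=n-1$, and $L$ is semi-ample if $n\le3$.
\end{theorem}

\begin{proof}
We use induction on $n$. By Lemma \ref{covered}, it suffices to show that $X$ is covered by $L$-trivial curves. This is clear for $n=1$. Suppose that it fails for some $n\ge2$.

By Lemma \ref{ss}, $K_X\cdot L^{n-1}=0$ and Proposition \ref{null} applies. Replace $X$ by the birational model found there, and $L$ by $L+N_1+N_2$. The new $L$ still has (T), and its trivial curves do not cover $X$. By Lemma \ref{num}(2) and (3), we are in Setting \ref{set}.

\emph{Step 1: $\kappa(L)\ge n-2$.} By Proposition \ref{key} and Lemma \ref{coh}(3),
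$$h^0(V,tL)=ct^{n-2}+h^1(V,tL)+O(t^{n-3}).$$
We are done if $c>0$. If $c=0$, let $D$ be as in Proposition \ref{key}. Apply Lemma \ref{coh}(3) to the ideal of $D$, and Lemma \ref{coh}(1) to $\sO_{D^\nu}/\sO_D$ and $\sO_{D^\nu}$. Together with Riemann--Roch on $D^\nu$, this gives
\begin{align*}
h^1(V,tL)&\ge h^1(D^\nu,tL)-O(t^{n-3})\\
&=h^0(D^\nu,tL)+\frac{K_{D^\nu}\cdot L^{n-2}}{2(n-2)!}\,t^{n-2}+O(t^{n-3}).
\end{align*}
If $K_{D^\nu}\cdot L^{n-2}>0$, the second term grows like $t^{n-2}$. Otherwise $K_{D^\nu}\cdot L^{n-2}=0$, and by induction the first term grows like $t^{n-2}$ for divisible $t$.

\emph{Step 2: the Iitaka fibration.} Let $d=\kappa(L)\in\{n-2,n-1\}$. After a birational modification, there are a fibration $f:X\to Z$ with $\dim Z=d$ and an ample $\Q$-divisor $H$ on $Z$ such that $L-f^*H$ is $\Q$-linearly equivalent to an effective divisor. Then
$$0\le L^{n-d}\cdot(f^*H)^d\le L^n=0.$$
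If $d=n-1$, the general fibres are $L$-trivial curves, a contradiction.

So $d=n-2$, and the generic fibre $S$ is a normal surface. Lemma \ref{num}(2), applied to $L\cdot(f^*H)^{n-2}$, gives $K_S\cdot L=0$. A multiple of $L|_S$ is linearly equivalent to an effective divisor $G_S$. It is nonzero, as $L$-trivial curves do not cover $X$. Property (T) on the fibre over a generic closed point shows that $\sO_{G_S}(G_S)$ is torsion. By Lemma \ref{surface}, $\kappa(L|_S)\ge1$. Therefore
$$\kappa(L)=\kappa(L+f^*H)\ge\kappa(L|_S)+\dim Z\ge n-1,$$
a contradiction.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{main}
Let $(X,B)$ be a projective lc pair of dimension $n$ over a field $k$ of characteristic $p>0$. If $K_X+B$ is nef and $\nu(K_X+B)=n-1$, then $\kappa(K_X+B)=n-1$. If moreover $n\le3$, then $K_X+B$ is semi-ample.
\end{theorem}

\begin{proof}
We may assume $k=H^0(X,\sO_X)$. Let $L$ be a Cartier multiple of $K_X+B$, let $k'\supseteq k$ be uncountable and algebraically closed, and let $Y$ be the normalization of $(X_{k'})_{\mathrm{red}}$. On $Y$ the divisor $L$ is nef with $\nu(L)=n-1$, and it has (T) by Theorem \ref{torsion}.

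By Tanaka's theorem \cite{Tan}, the pullback of $K_X$ is linearly equivalent to $K_Y$ plus an effective divisor. Since $K_X\cdot L^{n-1}=-B\cdot L^{n-1}\le0$, we get $K_Y\cdot L^{n-1}\le0$. So Theorem \ref{special} gives both conclusions on $Y$.

As $X$ is normal, $Y\to X_{k'}$ is a finite universal homeomorphism. Hence suitable $p$-power powers of sections on $Y$ descend to $X_{k'}$. Global sections commute with the extension $k\subseteq k'$, so both conclusions hold on $X$.
\end{proof}

\end{document}
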